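\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\s}[1]{\mathscr{#1}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Oh}{\widehat{\mathscr{O}}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\cotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\ket}{\mathrm{k\acute{e}t}}
\newcommand{\proket}{\mathrm{prok\acute{e}t}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sen}{Sen}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tr}{Tr}
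\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title{Geometric Sen theory at infinite level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend geometric Sen theory from log smooth rigid spaces to the $p$-adic Lie towers over them whose Sen map has constant rank. The kernel of the Sen map is a foliation, and it serves as the tangent bundle of the tower. For towers of arbitrary rank over arbitrary rigid spaces, we determine in every degree the support of the cohomology of the completed structure sheaf.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and $C$ a complete algebraically closed extension of $\bb{Q}_p$. Building on the work of Pan \cite{Pan}, Rodr\'iguez Camargo \cite{RC} attaches to every relative locally analytic sheaf on a log smooth rigid space $X$ a Higgs field that computes its pro-Kummer-\'etale cohomology. Given a torsor $\wt X\to X$ under a $p$-adic Lie group $G$, his theorem applies to the locally analytic functions on $G$. It does not apply to the continuous functions, whose cohomology is that of the tower $\wt X$ itself, nor to sheaves which exist only on $\wt X$. In this paper we construct geometric Sen theory over $\wt X$.

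Let $X$ be a smooth rigid space of dimension $d$ over $C$, with the log structure of a normal crossing divisor, and let $\s T_X$ be the dual of $\Omega^1_X(\log)$. An \emph{interior point} is a classical point outside the divisor. Let $G$ be a compact $p$-adic Lie group and $\wt X\to X$ a pro-Kummer-\'etale $G$-torsor, with Sen map \cite[Theorem 1.0.4]{RC}
\[
\Sen_{\wt X}:\s T_X\otimes\Oh(1)\to(\Lie G)_{\ket}\otimes\Oh .
\]
We denote by $\wt X_{\ket}$ the site formed by the pullbacks to $\wt X$ of the qcqs Kummer-\'etale spaces over its finite levels. We write $\nu:X_{\proket}/\wt X\to\wt X_{\ket}$ for the projection and put $\OO_{\wt X}=\nu_*\Oh$. Almost mathematics refers to the maximal ideal of $\mathcal O_C$.

\begin{definition}\label{DefSheaf}
An $\Oh$-module $\s F$ on $X_{\proket}/\wt X$ is \emph{relative locally analytic} if, locally on $\wt X_{\ket}$, it has a $p$-adically complete $\Oh^+$-lattice which is almost free modulo $p^\epsilon$ for some $\epsilon>0$. For $G=1$ this is \cite[Definition 1.0.1]{RC}.
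\end{definition}

\begin{definition}
The \emph{corank} of $\wt X$ at a classical point is the dimension of the kernel of $\Sen_{\wt X}$ at that point. A \emph{null polydisc} is a map from a closed polydisc to the complement of the divisor which is injective on tangent spaces at the centre and lifts to $\wt X$.
\end{definition}

\begin{theo}[\S\ref{ssProofA}]\label{TheoA}
Suppose that $\wt X$ has constant corank $e$. Then the kernel of $\Sen_{\wt X}$ comes from a subbundle $\s K\subset\s T_X$ which is closed under the Lie bracket, and every interior point is the centre of a null polydisc of dimension $e$. Put
\[
\Omega^i_{\wt X}=\OO_{\wt X}\otimes_{\OO_X}{\textstyle\bigwedge^i}\s K^\vee .
\]
Every relative locally analytic sheaf $\s F$ on $\wt X$ carries a Higgs field
$\theta_{\s F}:\s F\to\s F\otimes\Omega^1_{\wt X}(-1)$, and the following hold.
\begin{enumerate}
\item $\theta_{\s F}$ is functorial in $\s F$.
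\item If $H^i(\theta_{\s F},\s F)$ denotes the cohomology sheaves of the Higgs complex, there are natural isomorphisms
\[
R^i\nu_*\s F\cong\nu_*H^i(\theta_{\s F},\s F).
\]
In particular $R^i\nu_*\Oh\cong\Omega^i_{\wt X}(-i)$.
\item $\theta_{\s F}=0$ if and only if $\s F$ has a Banach basis locally on $\wt X_{\ket}$.
\item If the tower is defined over a discretely valued field $K$ with perfect residue field and $C=\widehat{\overline K}$, the formation of $\theta_{\s F}$ is Galois equivariant.
\item Let $\wt Y\to Y$ be another tower of constant corank and $f:\wt Y\to\wt X$ a morphism over a map $Y\to X$. Then pullback of forms induces $f^*\Omega^1_{\wt X}\to\Omega^1_{\wt Y}$, and this map carries $f^*\theta_{\s F}$ to $\theta_{f^*\s F}$.
\item For $\wt U$ in a basis of $\wt X_{\ket}$, the functions of finite level are dense in $\OO_{\wt X}(\wt U)$.
\end{enumerate}
\end{theo}

\begin{remark}
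For $G=1$ this is \cite[Theorem 1.0.3]{RC} over $C$, apart from the splitting of $R\nu_*\Oh$ recorded there in part (4). We use that theorem in the proof. By (3) and (5), a relative locally analytic sheaf on $X$ acquires Banach bases locally on $\wt X_{\ket}$ exactly when its Sen operator vanishes along $\s K$.
\end{remark}

The Leray spectral sequence and the primitive comparison theorem \cite[Theorem 6.2.1]{DLLZ} give a Hodge--Tate spectral sequence for completed cohomology.

\begin{cor}
If moreover $X$ is proper, there is a spectral sequence
\[
H^a(\wt X_{\ket},\Omega^b_{\wt X})(-b)\Longrightarrow
H^{a+b}\big(R\Gamma(\wt X,\bb Z_p)\cotimes^L_{\bb Z_p}\mathcal O_C\big)[1/p].
\]
\end{cor}

When the rank jumps, no vector bundle can in general take the place of $\Omega^1_{\wt X}$ (Example \ref{ExJump}). The Sen map nevertheless determines where each cohomology group lives. In the next theorem there is no log structure, $X$ may be singular, and cohomology is taken on the $v$-site. We write $\wt Z$ for the preimage in $\wt X$ of a subspace $Z\subset X$.

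\begin{theo}[\S\ref{ssProofB}]\label{TheoB}
Let $X$ be any rigid space over $C$ and $\wt X\to X$ a pro-\'etale torsor under a compact $p$-adic Lie group. There are Zariski closed subsets $X=X(0)\supset X(1)\supset\cdots$ with the following properties, for every affinoid open $U\subset X$.
\begin{enumerate}
\item $U$ has a finite stratification by smooth connected Zariski locally closed subspaces $S$ such that $\wt S\to S$ has constant corank $e_S$. For any such stratification,
\[
U(i):=U\cap X(i)=\bigcup_{e_S\geq i}\overline S .
\]
\item $H^i(\wt U,\Oh)\neq0$ if and only if $U(i)\neq\emptyset$.
\item For $j\geq i\geq1$ the restriction $H^j(\wt U,\Oh^+)\to H^j(\wt{U(i)},\Oh^+)$ is an almost isomorphism. The same holds with coefficients in any $p$-torsion free, $p$-adically complete $\Oh^+$-module on $\wt U$ which is almost free modulo some $p^\epsilon$.
\end{enumerate}
\end{theo}

Earlier work on the structure of $\wt X$ centres on corank zero, where \cite[Conjecture 3.3.5]{RC} predicts a perfectoid space. Tongmu He proved a stalkwise version of this prediction \cite{He}, and Bellovin, Cai and Howe proved the conjecture for covers of abelian varieties \cite{BCH}. Qiu and Yu showed that a perfectoid tower can have points of positive corank, and that over a curve such points are isolated \cite{QY}. We need the case of corank zero as an auxiliary step and prove it in \S\ref{ssDeep}, but our subject is the higher cohomology that appears in positive corank.

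Canonical Higgs fields are also known on spaces which are smooth over a perfectoid base; see Heuer \cite{Heu} and the relative Hodge--Tate stacks of \cite{ALRS}. The towers of Theorem \ref{TheoA} need not be of this form, even locally. The simplest example also illustrates the proof.

\begin{exam}
Let $a\in\bb Z_p\setminus\bb Q$ and $\Lambda=\{(x,y)\in\bb Z[1/p]^2: ax-y\in\bb Z_p\}$. The completed group algebra $C\langle\Lambda\rangle$ defines a $\bb Z_p$-torsor $\wt X$ over the two-dimensional torus, with Sen operator $\dlog T_1+a\dlog T_2$. Here $\s K$ is spanned by $aT_1\partial_{T_1}-T_2\partial_{T_2}$. This derivation multiplies $T_1^xT_2^y$ by $ax-y$, so it stays bounded on the tower and its flow lifts to $\wt X$.

If $\wt X$ were smooth over a perfectoid space near the Gauss point, the relative dimension would be the rank of $R^1\nu_*\Oh$, namely one. The residue field $k(\Lambda)$ of that point, where $k$ is the residue field of $C$, would then have transcendence degree at most one over a perfect subfield. But $\bigcap_np^n\Lambda=0$, and expansion in Hahn series shows that $\bigcap_nk(p^n\Lambda)=k$.
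\end{exam}

In general we begin by comparing the torsor, on small polydiscs, with the Kummer covers attached to its abelian subquotients. This shows that $\s K$ is integrable and that the tower splits along its leaves, on polydiscs of a uniform radius. We then adjoin $p$-power roots of $e$ functions which are coordinates on the leaves. The resulting tower is deeply ramified: the required elements of trace one are ratios of volume forms, produced by corestriction in top degree. Finally, restriction to the leaves transports the estimates for Tate's normalized traces from a single polydisc to the whole tower. Theorem \ref{TheoB} is obtained by assembling the strata with the help of plurisubharmonic weights.

\subsection*{An overview of the paper}
In \S\ref{sFol} we study the Sen operator on polydiscs and integrate its kernel. In \S\ref{ssDeep} and \S\ref{ssTate} we verify the axioms of Sen theory at infinite level, and in \S\ref{ssProofA} we prove Theorem \ref{TheoA}. In \S\ref{ssWeights} we develop cohomology with weights, which we use in \S\ref{ssProofB} to prove Theorem \ref{TheoB}.

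\section{The Sen foliation}\label{sFol}

\subsection{Recollections in geometric Sen theory}

We normalize $|p|=p^{-1}$, fix compatible powers $p^r\in C$ for $r\in\bb Q$, and trivialize Tate twists. We write $D^a(r)$ for the polydisc $|s_j|\leq|p|^r$ of dimension $a$, put $D^a=D^a(0)$, and write $\bb G^a(r)$ for the polydisc $|w_j-1|\leq|p|^r$. Congruences between forms on $D^a$ refer to the basis $ds_j$.

Toric charts are as in \cite[\S3.1]{RC}. The affinoids which admit one form a basis of $X_{\ket}$. On an affinoid in $X_{\ket}$ the spectral norm is the supremum over the interior points, and a function bounded away from zero at these points is a unit. We denote by $\kappa(u)\in H^1(-,\bb Z_p)$ the Kummer class of $u$. We use the following known facts.

\begin{itemize}
\item[(F1)] \cite[Theorem 2.4.4 and Corollary 2.1.4]{RC}. Let $(B,\Gamma)$ be a Sen theory in the sense of \cite[Definition 2.2.5]{RC}, with subrings $B_m$. Let $V$ be a continuous semilinear representation with a Banach basis which an open subgroup fixes modulo $p^\epsilon$. Then $V=B\cotimes_{B_m}S_m$ for $m\gg0$, where $S_m$ is a locally analytic representation with a Banach basis over $B_m$, and $S_{m'}=B_{m'}\cotimes_{B_m}S_m$ for $m'\geq m$. The derived locally analytic vectors of $V$ are $S=\varinjlim S_m$, in degree $0$, and $H^i(\Gamma,V)=H^i(\Lie\Gamma,S)^\Gamma$.

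\item[(F2)] \cite[Theorems 3.3.2 and 3.3.4]{RC}. On a toric chart with coordinates $z_j$ and Galois generators $\gamma_j$, the Sen operator of a sheaf is the linear extension of $\sum_j\log\gamma_j\cdot\dlog z_j$ from the locally analytic vectors. It commutes with pullback. The Kummer torsor of $T$ has Sen operator $\dlog T$.

\item[(F3)] \cite[Proposition 3.23]{Survey}, \cite[\S\S3.1--3.3]{RC}. For $Y\in X_{\ket}$ there are functorial, multiplicative, $\OO(Y)$-linear maps $\HT:H^i(Y,\Oh)\to H^0(Y,\Omega^i(\log))$ with $\HT(\kappa(u))=\dlog u$. On the torus, $\HT$ sends $H^i(\Oh^+)$ to forms with integral coefficients \cite[Lemma 5.5]{Hodge}. Restricting to the torus $|1+s_j|=1$ and using the maximum principle, we see that the same is true on $D^a$.

\item[(F4)] If $M$ is a derived $p$-complete complex and $M/^Lp^\epsilon$ is almost concentrated in degrees $\leq m$, then so is $M$.
\end{itemize}

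Fix a closed embedding $G\subset\GL_h(\bb Z_p)$ \cite[Theorem 7.19]{DDMS}, and let $\bb L$ be the associated local system. Let $G_n$ be the subgroup of elements congruent to $1$ modulo $p^n$, and $X_n=\wt X/G_n$. Over $\wt X$ the Sen operator $\theta$ of $\bb L$ is a matrix of $1$-forms, and the common kernel of its entries is the kernel of $\Sen_{\wt X}$.

\begin{lem}\label{LemRank}
The locus where the corank is at least $i$ is Zariski closed. If the corank is constant, there is a unique subbundle $\s K\subset\s T_X$ such that the entries of $\theta$ span $\s K^\perp\otimes\Oh$.
\end{lem}
\begin{proof}
Work on a toric chart over which $\bb L/p$ is constant, and apply (F1) to $\mathrm{End}(\bb L)\otimes\Oh$. The values of $\theta$ on a basis of $\s T_X$ are $\Gamma$-invariant, so they lie in some $S_m$. Thus, over a finite Kummer-\'etale cover, $\theta$ is the base change of a map of ordinary vector bundles $\s T_X\to S_m$. This gives the first assertion. If the rank is constant, then, the cover being reduced, the kernel defines a map from the cover to a Grassmannian of $\s T_X$. Its value at a classical point depends only on the image of that point in $X$, so it descends.
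\end{proof}

\subsection{The Sen operator on a polydisc}

In this subsection $\bb L$ is a $\bb Z_p$-local system on a unit polydisc $D$. A basis of its fibre at the origin defines the monodromy representation $\rho$ and, over the cover trivializing $\bb L$, the matrix $\theta=(\theta_{\alpha\beta})$. If $\bb L/p^n$ is constant, the entries of $p^{-n}(\rho-1)$ are characters with values in $\bb Z/p^n$. Since $\mathrm{Pic}(D)=0$, they are the Kummer classes of units $u_{\alpha\beta}$. The use of these abelian subquotients goes back to Sen \cite{Sen}. The next proof is the approximation argument of \cite{Fal,BC}, with explicit constants.

\begin{lem}\label{LemApprox}
Suppose that $\bb L/p^n$ is constant, with $n\geq6$. Over the torus $\bb T=\{|1+s_j|=1\}$, which contains the origin, we have
\[
\theta_{\alpha\beta}\equiv p^n\dlog u_{\alpha\beta}\pmod{p^{2n-3}}.
\]
\end{lem}
\begin{proof}
Put $z_j=1+s_j$ and $R^+=\OO^+(\bb T)$. Let $\bb T_\infty$ be the perfectoid torus, with group $\Gamma$. Write $\Oh^+(\bb T_\infty)=R^+\oplus N$, where $N$ is spanned by the monomials with non-integral exponent. Put $a=n-1$.

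As $\bb L\otimes\Oh^+$ is almost acyclic on $\bb T_\infty$, it has a basis there which is congruent modulo $p^a$ to the constant basis. This basis is a matrix $Q\equiv1\bmod p^a$ of functions on the cover of $\bb T_\infty$ trivializing $\bb L$, with $g(Q)=\rho(g)^{-1}Q$. Let $A_\gamma=Q^{-1}\gamma(Q)\equiv1\bmod p^a$ be its cocycle.

Suppose that $A_\gamma=A^0_\gamma+p^bE_\gamma$, where $b\geq a$, the entries of $A^0_\gamma$ lie in $R^+$ and those of $E_\gamma$ lie in $N$. The cocycle relation shows that $E$ is an additive cocycle modulo $p^a$. Since $p$ kills $H^1(\Gamma,N/p^a)$, we have $pE_\gamma\equiv F-\gamma F\bmod p^a$ for a matrix $F$ over $N$. Replacing $Q$ by $Q(1+p^{b-1}F)$ gives a cocycle congruent to $A^0_\gamma$ modulo $p^{\min(a+b-1,\,2b-2)}$, hence modulo $p^{b+1}$. In the limit we obtain $Q\equiv1\bmod p^{n-2}$ whose cocycle is a homomorphism $A:\Gamma\to\GL_h(R^+)$ congruent to $1$ modulo $p^{n-1}$.

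By (F2), and by direct expansion, we have modulo $p^{2n-3}$
\begin{gather*}
\theta=\sum_jQ\log(A_{\gamma_j})Q^{-1}\dlog z_j\equiv\sum_j(A_{\gamma_j}-1)\dlog z_j,\\
(g,\gamma)Q-Q=\rho(g)^{-1}QA_\gamma-Q\equiv(A_\gamma-1)-(\rho(g)-1).
\end{gather*}
By the second line, the class $p^n\kappa(u_{\alpha\beta})-\sum_j(A_{\gamma_j}-1)_{\alpha\beta}\,\kappa(z_j)$ is divisible by $p^{2n-3}$ in $H^1(\bb T,\Oh^+)$. Apply $\HT$, and use (F3) and the first line.
\end{proof}

\begin{lem}\label{LemRoot}
Let $u$ be a unit on $D^a\times D^b$ which equals $1$ on $0\times D^b$. Suppose that $u^{-1}\partial u/\partial s_j\equiv0\bmod p^m$ for $j\leq a$, where $m\geq3$. Then $u$ is a $p$-th power on $D^a(p^{3-m})\times D^b$.
\end{lem}
\begin{proof}
Write formally $\log u=\sum_{I\neq0}c_Is^I$ with $c_I\in\OO(D^b)$. Then $v_p(c_I)\geq m-\log_p|I|$. For $r=p^{3-m}$ we have $r|I|\geq\log_p(r|I|)=3-m+\log_p|I|$. So $v_p(c_I)+r|I|$ is at least $3$, and it tends to infinity. Hence $\exp(p^{-1}\log u)$ converges on $D^a(r)\times D^b$.
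\end{proof}

\begin{lem}\label{LemSplit}
Suppose that $\bb L/p^6$ is constant on $D$.
\begin{enumerate}
\item If $D=D^a$ and $\theta\equiv0\bmod p^9$, then $\bb L/p^n$ is constant on $D^a(n-6)$ for all $n\geq6$.
\item If $D=D^a\times D^b$, if $\bb L$ is constant on $0\times D^b$, and if $\theta(\partial/\partial s_j)=0$ for $j\leq a$, then $\bb L$ is constant on $D^a(2)\times D^b$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Assume the claim for $n$ and rescale $D^a(n-6)$ to the unit polydisc. Then $\theta\equiv0\bmod p^{n+3}$. Lemma \ref{LemApprox} and the maximum principle give $\dlog u_{\alpha\beta}\equiv0\bmod p^3$. By Lemma \ref{LemRoot}, the $u_{\alpha\beta}$ become $p$-th powers when the radius is multiplied by $|p|$. This is the claim for $n+1$.

(2) Suppose that $\bb L/p^n$ is constant on $D^a(r_n)\times D^b$, where $r_6=0$, and rescale. The restriction of $u_{\alpha\beta}$ to $0\times D^b$ is a $p^n$-th power, so we may assume that it is $1$. By Lemma \ref{LemApprox}, Lemma \ref{LemRoot} applies with $m=n-3$. We can therefore take $r_{n+1}=r_n+p^{6-n}$, and all the $r_n$ are less than $2$.
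\end{proof}

\subsection{Integrability}

\begin{prop}\label{PropLeaves}
If $\wt X$ has constant corank $e$, then every interior point is the centre of a null polydisc of dimension $e$, and $\s K$ is closed under the Lie bracket.
\end{prop}
\begin{proof}
We use induction on $e$, the case $e=0$ being trivial. Shrinking around the given point, we may assume that $X$ is a polydisc centred there, that $\bb L/p^6$ is constant, and that $\s K$ has a section $\xi$ such that $\xi(s_1)$ is a unit. Along $X'=\{s_1=0\}$ we have $\s T_X=\s T_{X'}\oplus\OO\xi$. So the tower over $X'$ has constant corank $e-1$, and there is a null polydisc $g:D^{e-1}\to X'$. For $M\gg0$ the formula
\[
f^*a=g^*\big(\exp(p^Ms\xi)\,a\big)
\]
defines a map $f:D^1\times D^{e-1}\to X$. It is injective on tangent spaces at the centre and sends $\partial/\partial s$ to $p^M\xi$. By (F2) and Lemma \ref{LemSplit}(2), its restriction to $D^1(2)\times D^{e-1}$ is null.

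The Sen operator vanishes on a null polydisc. Hence, near its centre, the polydisc just constructed is an integral manifold of $\s K$. The bracket of two sections of $\s K$ therefore lies in $\s K$ at every interior point, and so everywhere.
\end{proof}

\section{Sen theory over towers of constant corank}

\subsection{Deeply ramified towers}\label{ssDeep}

Let $U$ be an affinoid with a toric chart $(z_1,\dots,z_d)$. In this section finite and pro-finite covers are understood to be Kummer-\'etale and surjective. For a pro-finite cover $W=\varprojlim W_j$ of $U$ we put $\OO^{(+)}(W)=\varinjlim\OO^{(+)}(W_j)$. We borrow the following term from Coates and Greenberg \cite{CG}.

\begin{definition}
$W$ is \emph{deeply ramified} if, for every finite cover $W'\to W$ and every $\epsilon>0$, there is $\lambda\in p^{-\epsilon}\OO^+(W')$ with $\Tr_{W'/W}\lambda=1$.
\end{definition}

Since traces are transitive, it suffices to consider torsors under finite groups.

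\begin{lem}\label{LemDeep}
Let $W$ be deeply ramified. Then $H^i(W,\Oh^+)$ is almost zero for $i>0$, and $\Oh(W)$ is a perfectoid algebra in which $\OO(W)$ is dense. Every pro-finite cover of $W$ is deeply ramified.
\end{lem}
\begin{proof}
Adjoining all roots of the $z_j$ gives a log affinoid perfectoid cover. By \cite[Theorem 5.4.3]{DLLZ}, $R\Gamma(W,\OO^+/p^r)$ is thus almost the colimit of the complexes $R\Gamma(F,\OO^+(W')/p^r)$, where $W'\to W$ runs over the finite layers of this cover and $F$ is the Galois group. An element of $\OO^+(W')$ of trace $p^\epsilon$ shows that $p^\epsilon$ kills the higher $F$-cohomology of every semilinear $\OO^+(W')$-module. Hence $R\Gamma(W,\OO^+/p^r)$ is almost $\OO^+(W)/p^r$. This gives the vanishing and the density. It also shows that Frobenius is almost surjective on $\OO^+(W)/p$, because it identifies the sheaves $\OO^+/p^{1/p}$ and $\OO^+/p$. So the uniform algebra $\Oh(W)$ is perfectoid.

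For the last assertion, any finite cover of a pro-finite cover of $W$ is dominated by the pullback of a finite cover of $W$.
\end{proof}

\begin{prop}\label{PropDeep}
Let $\wt U\to U$ be a $G$-torsor with $G=G_6$. Suppose that $d$ of the entries of $\theta$, say $\theta_1,\dots,\theta_d$, form a basis of $\Oh\otimes\Omega^1_U(\log)$ over $\wt U$. Then $\wt U$ is deeply ramified.
\end{prop}
\begin{proof}
Put $U_n=\wt U/G_n$. Let $\chi_1,\dots,\chi_d\in H^1(U_n,\bb Z/p^n)$ be given by the entries of $g\mapsto p^{-n}(g-1)$ in the positions of $\theta_1,\dots,\theta_d$.

\emph{Step 1. Uniform Kummer coordinates.}
Let $\partial_j$ be the commuting derivations dual to the $\dlog z_j$. Choose $M$ such that $\|p^M\partial_j\|\leq|p|^2$ on $\OO(U)$ and $p^M\theta(\partial_j)\equiv0\bmod p^9$. For an interior point $x$ and $n\geq6$, define $\varphi_{x,n}:D^d\to U$ by
\[
\varphi_{x,n}^*a=\Big(\exp\big(p^{M+n-6}\textstyle\sum_js_j\partial_j\big)a\Big)(x).
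\]
This map avoids the divisor and pulls $\dlog z_j$ back to $p^{M+n-6}ds_j$. By Lemma \ref{LemSplit}(1), it lifts to $U_n$ with any prescribed centre above $x$.

On such a lift, $\chi_i$ is the Kummer class of a unit $u_i$ with $u_i(0)=1$, and $u_i$ has integral coefficients. By Lemma \ref{LemApprox}, the Jacobian matrix $J$ of $u=(u_i)$ at $0$ is congruent modulo $p^{n-3}$ to the value of $p^{M-6}(\theta_i(\partial_j))_{i,j}$ at a point of $\wt U$. The determinant of the latter matrix is a unit on the quasi-compact space $\wt U$. So there is a constant $c$, independent of $n$ and of the centre, such that $v_p(\det J)\leq c$ whenever $n>c+3$.

The map $s\mapsto p^{-c-1}J^{-1}(u(p^{c+1}s)-1)$ is the identity modulo $p$, hence an automorphism of $D^d$. Thus $u$ has a section over $\bb G^d(2c+1)$ sending $1$ to $0$. In other words, every interior point of $U_n$ is the centre of a map $\bb G^d(2c+1)\to U_n$ which factors through a lift of some $\varphi_{x,n}$ and pulls $\chi_i$ back to $\kappa(w_i)$.

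\emph{Step 2. An intermediate level.}
Fix a rational $\epsilon$ with $0<(d+1)\epsilon<1$. Choose $k$ such that the $p^k$-th power map sends $\bb G^d(\epsilon)$ into $\bb G^d(2c+1)$. Let $W'\to\wt U$ be a torsor under a finite group, pulled back from $Y'_0\to U_{n_0}$. The $\partial_j$ extend to bounded derivations of $\OO(Y_0')$, so $Y'_0$ splits over all the $\varphi_{x,n}$ once $n$ is large. Fix such an $n>\max(c+3,k,n_0)$.

Let $Y\to U_n$ be the $(\bb Z/p^k)^d$-torsor defined by the $\chi_i$. The map $\wt U\to U_n$ factors through $Y$. The $(\bb Z/p^{k+1})^d$-torsor defined by the $\chi_i$ is a $(\bb Z/p)^d$-torsor over $Y$, with classes $\chi'_i\in H^1(Y,\bb Z/p)$. Let $q:Y'\to Y$ be the pullback of $Y_0'$. Compose the maps of Step 1 with the $p^k$-th power map. We find that every interior point of $Y'$ is the centre of a map $\iota:\bb G^d(\epsilon)\to Y'$ with
\begin{equation}\label{eqIota}
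(q\iota)^*\chi_i'=\kappa(w_i)\bmod p .
\end{equation}

\emph{Step 3. Corestriction in top degree.}
The trace gives a surjection $q_*\Oh^+\to\Oh^+/p$. Its kernel is $\bb M\otimes\Oh^+$, where $\bb M$ is the local system $\ker(q_*\bb Z_p\to\bb F_p)$. The group $H^{d+1}(Y,\bb M\otimes\Oh^+)$ is almost zero, by (F4) and \cite[Proposition 6.1.1]{DLLZ} applied to the direct image of $\bb M/p$ on $U$. Hence there is $\alpha\in H^d(Y',\Oh^+)$ with
\[
\Tr\alpha\equiv p^\epsilon\,\chi_1'\cup\dots\cup\chi_d'\pmod p .
\]
Put $\omega=\dlog z_1\wedge\dots\wedge\dlog z_d$ and write $\HT(\alpha)=g'\omega$. Then $\HT(\Tr\alpha)=g\omega$ with $g=\Tr g'$.

Identify $\bb G^d(\epsilon)$ with $D^d$ by means of $t_i=p^{-\epsilon}(w_i-1)$. By (F3), the forms $\iota^*\omega$ and $\iota^*(g'\omega)$ are integral. By (F3) and \eqref{eqIota},
\[
\iota^*(g\omega)\equiv p^{(d+1)\epsilon}(w_1\cdots w_d)^{-1}\,dt_1\wedge\dots\wedge dt_d\pmod p .
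\]
Therefore $|g|\geq|p|^{(d+1)\epsilon}\max(1,|g'|)$ at every interior point of $Y'$. It follows that $g$ is a unit and that $\lambda=g'/g$ lies in $p^{-(d+1)\epsilon}\OO^+(Y')$. This element has trace $1$, and $\epsilon$ can be taken arbitrarily small.
\end{proof}

\subsection{Tate traces along the leaves}\label{ssTate}

For the rest of this section $\wt X$ has constant corank $e$.

\begin{definition}
An \emph{adapted chart} consists of a Kummer-\'etale map $U\to X_n$, where $n\geq6$ and $U$ is an affinoid admitting a toric chart, together with sections $T_1,\dots,T_e$ of the log structure of $U$. We require that the $\dlog T_j$ and $d-e$ of the entries of $\theta$ form a basis of $\Oh\otimes\Omega^1_U(\log)$ over $\wt U=U\times_{X_n}\wt X$.
\end{definition}

Adapted charts form a basis of $\wt X_{\ket}$. Indeed, by Lemma \ref{LemRank} one can choose at each point $e$ coordinates of a toric chart and $d-e$ entries of $\theta$ which are independent. They remain so on a neighbourhood, which comes from a finite level.

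Given an adapted chart, let $\wt U_\infty\to\wt U$ be the torsor under $\Gamma=\bb Z_p^e$ obtained by adjoining the $p$-power roots of the $T_j$. Let $\gamma_j$ be the standard generators of $\Gamma$, and put $B=\Oh(\wt U_\infty)$. Embed $\Gamma$ in the diagonal torus of $\GL_e(\bb Z_p)$ by $\gamma\mapsto\exp(p^6\gamma)$. Proposition \ref{PropDeep} then applies to the $G_n\times\Gamma$-torsor $\wt U_\infty\to U$, so $\wt U_\infty$ is deeply ramified.

\begin{lem}\label{LemUniform}
There is $r>0$ such that every interior point $x$ of $\wt U$ is the centre of a map $\psi_x:\bb G^e(r)\to\wt U$ with $\psi_x^*T_j=T_j(x)w_j$. Any map from a polydisc to $\wt U$ with centre $x$ factors through $\psi_x$ near the centre.
\end{lem}
\begin{proof}
Let $\xi_1,\dots,\xi_e$ be the basis of $\s K$ dual to the $\dlog T_j$. The brackets $[\xi_i,\xi_j]$ lie in $\s K$ by Proposition \ref{PropLeaves} and are killed by the $\dlog T_k$, so they vanish. For $M\gg0$, independently of $x$, the formula $a\mapsto(\exp(p^M\sum s_j\xi_j)a)(x)$ defines a map $D^e\to U$ on which $\theta$ vanishes. By Lemma \ref{LemSplit}(2) with $b=0$, it lifts to $\wt U$ over $D^e(2)$. The functions $T_j/T_j(x)=\exp(p^Ms_j)$ identify $D^e(2)$ with $\bb G^e(M+2)$.

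Any map $f$ from a polydisc to $\wt U$ kills $\theta$, so it is tangent to $\s K$. Thus $d(f^*a)=\sum_jf^*(\xi_ja)\dlog f^*T_j$ for all functions $a$ of finite level. These equations determine the Taylor expansion of $f$ from its centre and the $f^*T_j$. Hence $f=\psi_x\circ(f^*T_j/T_j(x))_j$ near the centre.
\end{proof}

\begin{prop}\label{PropTate}
The normalized traces make $(B,\Gamma)$ a Sen theory, with $B_m=B^{p^m\Gamma}$. Moreover $\OO(\wt U)$ is dense in $B_0=\OO_{\wt X}(\wt U)$.
\end{prop}
\begin{proof}
For a smooth vector $b$, let $R^j_mb$ be the average of its orbit under $\gamma_j^{p^m\bb Z_p}$. Consider the following assertion: for all $\epsilon>0$ and $k\geq0$, and for $m\gg0$,
\begin{equation}\label{eqTate}
\|R_m^jb\|\leq p^\epsilon\|b\|\ \text{ for all }b,\qquad
\|b\|\leq p^\epsilon\|(\gamma_j^{p^k}-1)b\|\ \text{ if }R^j_mb=0 .
\end{equation}
It holds on the toric tower $\bb G^e(r)_\infty$ of the rational subset $\bb G^e(r)$ of the torus, by \cite[Proposition 2.2.14 and Example 2.5.3]{RC}. By Lemma \ref{LemUniform}, every interior point of $\wt U_\infty$ lies in the image of a $\Gamma$-equivariant map $\bb G^e(r)_\infty\to\wt U_\infty$. Pullback along these maps commutes with the $R^j_m$, and the norm of a function in $\OO(\wt U_\infty)$ is the supremum of the norms of its pullbacks. So \eqref{eqTate} holds on $\OO(\wt U_\infty)$, with the same constants.

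By Lemma \ref{LemDeep}, $B$ is perfectoid and $\OO(\wt U_\infty)$ is dense in it. The $R^j_m$ thus extend to commuting $\Gamma$-equivariant projectors of $B$, which converge pointwise to the identity. For $m\geq k$ the operator $\gamma_j^{p^k}-1$ is bijective on $\ker R^j_m\cap\OO(\wt U_\infty)$. By \eqref{eqTate}, for $m\gg0$ it has an inverse of norm at most $p^\epsilon$ on $\ker R_m^j\subset B$. These are the axioms of a Sen theory.

Composing with averages over finite groups, we see that for every $m\geq0$ the operator $R^1_m\cdots R^e_m$ is a bounded projector onto $B^{p^m\Gamma}$. For $m=0$ it sends $\OO(\wt U_\infty)$ to $\OO(\wt U)$, which gives the density.
\end{proof}

\subsection{The geometric Sen operator at infinite level}\label{ssProofA}

We now prove Theorem \ref{TheoA}. The assertions about $\s K$ are Lemma \ref{LemRank} and Proposition \ref{PropLeaves}, and part (6) is contained in Proposition \ref{PropTate}.

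\subsubsection{Construction and functoriality}

Take an adapted chart on which $\s F$ has a lattice as in Definition \ref{DefSheaf}. By Lemma \ref{LemDeep} and (F4), this lattice is almost acyclic on $\wt U_\infty$. Its basis modulo $p^\epsilon$ therefore lifts after multiplication by an arbitrarily small power of $p$. As in \cite[Remark 3.2.2]{RC}, we get $\s F|_{\wt U_\infty}=V\cotimes_B\Oh$, where $V=\s F(\wt U_\infty)$ satisfies the hypothesis of (F1).

Since $\Gamma$ acts on each $B_m$ through a finite quotient, the operator $\log\gamma_j$ on $S$ extends to a $B$-linear endomorphism $\theta_j$ of $V$. The $\theta_j$ commute with each other and with $\Gamma$. Hence
\[
\theta_{\s F}=\sum_{j=1}^e\theta_j\otimes\dlog T_j|_{\s K}
\]
is a Higgs field on $\s F|_{\wt U}$, and it is functorial in $\s F$.

A basis of $S_m$ pulls back to a locally analytic basis on $\bb G^e(r)_\infty$. By (F2), $\psi_x^*\theta_{\s F}$ is thus the usual Sen operator of $\psi_x^*\s F$. Lemma \ref{LemUniform} and (F2) then give:
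\begin{equation}\label{eqChar}
f^*\theta_{\s F}=\theta_{f^*\s F}\quad\text{for every map $f$ from a polydisc to the interior of $\wt U$.}
\end{equation}
A matrix over $B$ is determined by its values at interior points, so \eqref{eqChar} characterizes $\theta_{\s F}$. The local Higgs fields therefore glue, which gives (1). Part (4) follows from \eqref{eqChar} by transport of structure.

In (5), a null polydisc of $Y$ maps to a polydisc which lifts to $\wt X$. So the differential of $Y\to X$ sends the foliation of $Y$ into that of $X$. By \eqref{eqChar}, the two Higgs fields on $f^*\s F$ agree on all null polydiscs, and hence are equal.

If $\theta_{\s F}=0$, an open subgroup $\Gamma'\subset\Gamma$ acts trivially on the locally analytic Banach representation $S_m$. A basis of $S_m$ is then a Banach basis of $\s F$ over $\wt U_\infty/\Gamma'$. The converse is clear, and (3) follows.

\subsubsection{Cohomology}

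It remains to prove (2). Put $P(W)=H^i(\theta_{\s F},\s F(W))$, and let $\s H=H^i(\theta_{\s F},\s F)$ be the sheafification of $P$.

\emph{Step 1. Group cohomology.}
By acyclicity on $\wt U_\infty$ and (F1),
\[
H^i(\wt U,\s F)=H^i(\Gamma,V)=\varinjlim_mH^i(\theta_{\s F},S_m)^\Gamma .
\]
Fix a large $m_0$, and choose $k\geq m_0$ such that the $\gamma_j^{p^k}$ act on $S_{m_0}$ by matrices congruent to $1$ modulo $p$. For $m\geq m_0$ we have a decomposition, stable under $\Gamma$ and the $\theta_j$,
\[
V=S_m\oplus\bigoplus_{j=1}^eS_{m_0}\cotimes_{B_{m_0}}R_m^1\cdots R_m^{j-1}(1-R_m^j)B .
\]
For $m\gg0$, \eqref{eqTate} and a geometric series show that $\gamma_j^{p^k}-1$ is invertible on the $j$-th summand. Thus $H^i(\theta_{\s F},S_m)^\Gamma=P(\wt U_\infty)^\Gamma$. An element $\gamma$ close to $1$ acts on $S_m$ as $\exp(\sum a_j\theta_j)$, which is homotopic to the identity on the Higgs complex by a homotopy depending continuously on $\gamma$. We conclude that
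\begin{equation}\label{eqEq}
H^i(\wt U,\s F)=\mathrm{eq}\big(P(\wt U_\infty)\rightrightarrows P(\wt U_\infty\times\Gamma)\big).
\end{equation}

\emph{Step 2. Pro-finite descent.}
Let $W'\xrightarrow{\pi}W\to\wt U_\infty$ be pro-finite covers. We claim that
\[
0\to P(W)\to P(W')\to P(W'\times_WW')
\]
is exact. An element of a completed colimit involves only countably many indices, so we may assume that $W'=\varprojlim_{j\in\bb N}W_j$ with $W_0=W$. By Lemma \ref{LemDeep} there are $\lambda_j\in p^{-2^{-j}}\OO^+(W_j)$ of trace $1$ over $W_{j-1}$. The retractions $b\mapsto\Tr(\lambda_jb)$ compose to a bounded $\Oh(W)$-linear retraction $\sigma:\Oh(W')\to\Oh(W)$. Their base changes give a retraction $\sigma'$ of $\mathrm{pr}_1^*$ with $\sigma'\mathrm{pr}_2^*=\pi^*\sigma$. After tensoring with $V$ these maps commute with $\theta_{\s F}$, so they act on $P$. Hence $\pi^*$ is injective on $P$, and $\mathrm{pr}_1^*y=\mathrm{pr}_2^*y$ implies $y=\pi^*\sigma y$.

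\emph{Step 3. Sheafification.}
Let $W$ be a pro-finite cover of $\wt U_\infty$. After localization on $\wt U_{\ket}$, every covering of $W$ is refined by a pro-finite cover. Indeed, it is refined by a pro-finite cover of a Kummer-\'etale cover. The latter comes from a finite level of $W\to\wt U$. Locally on $\wt U_{\ket}$ that finite level splits, and the Kummer-\'etale cover acquires a section.

By Step 2, an element of $P(W)$ which dies in $\s H(W)$ is therefore zero locally on $\wt U_{\ket}$. Likewise a section of $\s H(W)$ is, locally on $\wt U_{\ket}$, represented by some $y\in P(W')$ with $W'\to W$ pro-finite. By what we just proved, the two pullbacks of $y$ to $W'\times_WW'$ agree locally on $\wt U_{\ket}$, and then $y$ descends to $W$. So $P(W)\to\s H(W)$ becomes an isomorphism after sheafification on $\wt U_{\ket}$. Applying this to the two terms of \eqref{eqEq}, we get $R^i\nu_*\s F\cong\nu_*\s H$ over $\wt U$.

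\emph{Step 4. Independence of the chart.}
These isomorphisms are natural in $\s F$ and are the identity for $i=0$. They commute with the connecting maps of short exact sequences of relative locally analytic sheaves, since $\s F\mapsto S$ is exact by (F1). By induction on $i$, it suffices to find locally such a sequence $0\to\s F\to\s F'\to\s F''\to0$ in which $\s F\to\s F'$ kills Higgs cohomology in positive degrees.

After adjoining $p^m$-th roots of the $T_j$ and taking them as coordinates, we may assume that $V=B\cotimes_{B_0}S_0$, where $\gamma_j=\exp\theta_j$ on $S_0$ and $\theta_j\equiv0\bmod p^4$. Let $\Gamma$ act on $S'=S_0\langle pZ_1,\dots,pZ_e\rangle$ by translating the variables, and trivially on the coefficients. The map
\[
S_0\to S',\qquad y\mapsto\exp\big(\textstyle\sum_jZ_j\theta_j\big)y
\]
is equivariant, and it is split as a map of Banach modules by $Z=0$. Both $S'$ and $S'/S_0$ have Banach bases fixed modulo $p$, so they define sheaves $\s F'$ and $\s F''$. The Higgs complex of $S'$ is the de Rham complex in the variables $Z_j$. Our map factors through $S_0\langle p^2Z\rangle\to S_0\langle pZ\rangle$, which kills de Rham cohomology in positive degrees by termwise integration. This finishes the proof of Theorem \ref{TheoA}. \qed

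\section{Towers of arbitrary rank}

In this section there is no log structure, and cohomology is taken on the $v$-site. We use that $\Oh^+$ is almost acyclic on affinoid perfectoid spaces \cite[Proposition 8.8]{Diamonds}.

\subsection{Cohomology with weights}\label{ssWeights}

Let $Y$ be a spatial diamond over $C$. A \emph{weight} on $Y$ is a function on its rank one points of the form
\[
\phi=p^{-k}\log_p\max(|g_1|,\dots,|g_s|),
\]
where the $g_j\in\Oh(Y)$ have no common zero. Weights include the constants in $\bb Z[1/p]$, and they are stable under sums, maxima and division by $p$. Let $\OO_\phi\subset\Oh$ be the subsheaf defined by the condition $\log_p|g|\leq\phi$ at rank one points. Then $\OO_0$ is almost equal to $\Oh^+$, each $\OO_\phi$ is locally free of rank one over $\OO_0$, and $p^\epsilon\OO_\phi=\OO_{\phi-\epsilon}$.

\begin{definition}
We write $\cd Y\leq m$ if $H^i(Y,\OO_\phi)$ is almost zero for all $i>m$ and all weights $\phi$.
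\end{definition}

\begin{lem}\label{LemPerfd}
If $Y$ admits a $\bb Z_p^m$-torsor which is affinoid perfectoid, then $\cd Y\leq m$.
\end{lem}
\begin{proof}
The Cartan--Leray spectral sequence reduces us to the case where $m=0$ and $Y$ is affinoid perfectoid. By the approximation lemma \cite[Corollary 6.7]{Perfd}, we may assume that the $g_j$ have $p$-power roots, and hence that $k=0$. Adding a constant, we may also assume that $\phi\geq0$. The subset
\[
Y'=\{|g_jw|\leq1\text{ for all }j\}\subset Y\times\Spa C\langle w^{1/p^\infty}\rangle
\]
is affinoid perfectoid. Cover $Y$ by the rational subsets $Y_j$ on which $|g_j|$ is maximal. Over $Y_j$, the space $Y'$ is the perfectoid unit disc with coordinate $g_jw$, and $\OO_\phi=g_j\OO_0$. Taking the coefficient of $w$ exhibits the \v Cech complex of $\OO_\phi$ on $Y$ as a direct summand of the \v Cech complex of $\OO_0$ on $Y'$. The latter is almost acyclic.
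\end{proof}

The next argument imitates the bumping method of Andreotti and Grauert \cite{AG}. The density statement in it is the usual density of model functions, cf.\ \cite{Gub}. We write $\mathcal M(X)$ for the Berkovich spectrum of an affinoid $X$.

\begin{prop}\label{PropGlue}
Let $Y\to X$ be a map to an affinoid rigid space. Suppose that $\mathcal M(X)$ is covered by open sets $N_j$ whose preimages in $X$ are contained in rational subsets $U_j$ with $\cd Y_{U_j}\leq m$. Then $\cd Y\leq m$.
\end{prop}
\begin{proof}
We may assume that $1\leq j\leq s$. The differences of weights on $X$ form a $\bb Z[1/p]$-module of continuous functions on $\mathcal M(X)$ which contains $1$, separates points, and is stable under maxima. It is dense by the Stone--Weierstrass theorem. Truncating approximations to Urysohn functions, we find in it functions $\tau_j$ with values in $[0,1]$, with compact support in $N_j$, and with $\max_j\tau_j=1$.

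Put $\mu_0=0$ and $\mu_j=\max(\tau_1,\dots,\tau_j)$. Choose a weight $\beta$ and an integer $b$ such that $0\leq\beta\leq b$ and all the $\beta+\mu_j$ are weights. Given a weight $\phi$ on $Y$ and $\epsilon=p^{-k}$, set
\[
\phi_j=\phi+\epsilon(\beta+\mu_j).
\]
The sheaf $\OO_{\phi_j}/\OO_{\phi_{j-1}}$ vanishes outside the preimage of the support of $\tau_j$. By Mayer--Vietoris its cohomology on $Y$ equals its cohomology on $Y_{U_j}$, which is almost concentrated in degrees $\leq m$. The same is then true of $\OO_{\phi_s}/\OO_{\phi_0}\cong\OO_{\phi_0}/p^\epsilon$, and of $\OO_{\phi_0}$ by (F4). Finally $p^{\epsilon b}\OO_{\phi_0}\subset\OO_\phi\subset\OO_{\phi_0}$, so $p^{\epsilon b}H^i(Y,\OO_\phi)$ is almost zero for $i>m$. Let $\epsilon$ tend to $0$.
\end{proof}

To pass from one stratum to the next we use the ideal $(f^{1/p^\infty})$, as Bhatt and Scholze do in \cite[\S10]{BS}. Weights describe this ideal even when $f$ has no roots on $Y$.

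\begin{prop}\label{PropExcision}
Let $f\in\Oh^+(Y)$ have zero locus $Z$, and put $Y_r=\{|f|\geq|p|^r\}$. Suppose that $\cd Y_r\leq m$ for all $r\in\bb N$. Then, for every weight $\phi$, the fibre of $R\Gamma(Y,\OO_\phi)\to R\Gamma(Z,\OO_\phi)$ is almost concentrated in degrees $\leq m$.
\end{prop}
\begin{proof}
By (F4) we may work modulo $p$. The weights $\psi_k=\max(p^{-k}\log_p|f|,-1)$ increase with $k$. Put $\s J_k=\OO_{\phi+\psi_k}/p\OO_\phi$, and let $\iota:Z\to Y$ be the inclusion. We claim that
\[
\varinjlim_k\s J_k\to\OO_\phi/p\to R\iota_*(\OO_\phi/p)
\]
is almost an exact triangle. This can be checked on affinoid perfectoid spaces $\Spa(R,R^+)$ over $Y$ on which $\OO_\phi$ is free and $f$ has compatible $p$-power roots. There the first term is the ideal generated by these roots. The pullback of $Z$ is affinoid perfectoid, and its ring of integral functions modulo $p$ is almost $R^+/(p,f^{1/p^\infty})$. This proves the claim.

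The sheaf $\s J_k$ vanishes on the open set $\{|f|\leq|p|^{p^k}\}$. Its cohomology on $Y$ is thus its cohomology on $Y_{p^k}$, which is almost concentrated in degrees $\leq m$. We conclude because cohomology on the qcqs diamond $Y$ commutes with filtered colimits.
\end{proof}

\subsection{The support of the cohomology}\label{ssProofB}

\begin{lem}\label{LemConstCd}
If $X$ is a smooth affinoid and $\wt X$ has constant corank $e$, then $\cd\wt X\leq e$.
\end{lem}
\begin{proof}
By \cite[Lemma 5.2]{Hodge}, the closure of each rank one point $x$ lies in a rational subset admitting a toric chart. The complement of this subset has compact image in $\mathcal M(X)$, and that image does not contain $x$. By Proposition \ref{PropGlue} we may thus assume that $X$ has a toric chart.

Consider the finitely many determinants formed from $e$ of the $\dlog z_j$ and $d-e$ of the entries of $\theta$. Their absolute values are continuous functions without common zero on the compact space $\varprojlim_n\mathcal M(X_n)$. Hence, for some $n\geq6$, every point of $\mathcal M(X_n)$ has an open neighbourhood whose preimage in $X_n$ lies in a rational subset that underlies an adapted chart. For each adapted chart, $\wt U_\infty$ is affinoid perfectoid by Lemma \ref{LemDeep}. Apply Lemma \ref{LemPerfd}, and then Proposition \ref{PropGlue} over $X_n$.
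\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoB}]
We may assume that $X$ is reduced.

(1) Let $Z\subset U$ be irreducible and Zariski closed, and let $Z'\to Z$ be a resolution of singularities \cite{Tem}. By Lemma \ref{LemRank}, the corank of the tower over $Z'$ is constant outside a nowhere dense Zariski closed subset. The image of this subset in $Z$ is Zariski closed by properness, and nowhere dense. So $Z$ has a dense smooth Zariski open subset of constant corank. Noetherian induction gives the stratification.

If $e_S\geq i$, then by Proposition \ref{PropLeaves} every classical point of $S$ is the centre of a null polydisc of dimension $i$. Conversely, let $f:D^i\to U$ be null. A dense Zariski open subset of $D^i$ maps into a single stratum $S$. Then $f(D^i)\subset\overline S$, and $e_S\geq i$ by (F2). The classical points of $\bigcup_{e_S\geq i}\overline S$ are therefore exactly the limits of centres of null polydiscs of dimension $i$. This description is local and does not involve the stratification, so it defines $X(i)$.

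(3) We first show, by induction on the dimension, that
\begin{equation}\label{eqCd}
\cd\wt Z\leq i-1\quad\text{if the affinoid $Z\subset U$ has no null polydisc of dimension $i$.}
\end{equation}
The empty case is trivial, and we may take $Z$ reduced. By (1) there is a non-zero-divisor $f\in\OO^+(Z)$ such that $\{f\neq0\}$ is smooth, of locally constant corank. This corank is at most $i-1$ by Proposition \ref{PropLeaves}. Lemma \ref{LemConstCd} applies to the connected components of each $\{|f|\geq|p|^r\}$, and the induction hypothesis applies to $V(f)$. Proposition \ref{PropExcision} now gives \eqref{eqCd}.

Write $U(i)=V(f_1,\dots,f_s)$ with $f_k\in\OO^+(U)$, and put $Z_k=V(f_1,\dots,f_k)$, so that $Z_0=U$. The affinoids $Z_{k-1}\cap\{|f_k|\geq|p|^r\}$ do not meet $U(i)$, so \eqref{eqCd} applies to them. Using Proposition \ref{PropExcision} for each $k$, we see that the fibre of
\[
R\Gamma(\wt U,\Oh^+)\to R\Gamma(\wt{U(i)},\Oh^+)
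\]
is almost concentrated in degrees $\leq i-1$. The same then holds for direct sums of copies of $\Oh^+/p^\epsilon$, and by (F4) for the modules in the statement. This proves (3).

(2) If $U(i)=\emptyset$, the group vanishes by (3), or trivially when $i=0$. Otherwise there is a null polydisc $f:D^i\to U$. Choose units $u_1,\dots,u_i$ on $U$ with $f^*(\dlog u_1\wedge\dots\wedge\dlog u_i)\neq0$. By (F3), the class $\kappa(u_1)\cup\dots\cup\kappa(u_i)$ has non-zero image in $H^i(D^i,\Oh)$. As $f$ factors through $\wt U$, its image in $H^i(\wt U,\Oh)$ is non-zero.
\end{proof}

\begin{exam}\label{ExJump}
The following two towers show that the hypothesis of constant corank cannot be removed from Theorem \ref{TheoA}.
\begin{enumerate}
\item On $D^1$, the Kummer torsor of $1+ps^2$ has corank one at the origin and zero elsewhere. Here $X(1)=\emptyset$, so $R^1\nu_*\Oh=0$, although the cokernel of the Sen operator is not zero. Towers of this kind occur in \cite{BCH,QY}.
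\item On $D^2$, consider the $\bb Z_p^2$-torsor of the $p$-power roots of $1+ps_1$ and $1+ps_1s_2$. Here $X(1)=\{s_1=0\}$, and the torsor is trivial over this disc. Theorem \ref{TheoB} gives
\[
H^1(\wt X,\Oh)=C^0\big(\bb Z_p^2,C\langle s_2\rangle\big)\,ds_2 .
\]
The sheaf $R^1\nu_*\Oh$ is non-zero and supported over $s_1=0$, so it is not a vector bundle.
\end{enumerate}
\end{exam}

\begin{remark}
If $X(i)$ is smooth and the tower over it has constant corank, Theorems \ref{TheoA} and \ref{TheoB} together compute $R^j\nu_*\Oh$ for all $j\geq i$. In general we determine the supports of these sheaves but give no formula for them. We also do not treat Theorem \ref{TheoB} in the presence of a log structure.
\end{remark}

\begin{thebibliography}{DDMS99}

\bibitem[AG62]{AG} A.~Andreotti and H.~Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France \textbf{90} (1962).

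\bibitem[ALRS26]{ALRS} J.~Ansch\"utz, A.-C.~Le Bras, J.~E.~Rodr\'iguez Camargo and P.~Scholze, \emph{Rational analytic prismatization}, arXiv:2610.27918.

\bibitem[BC08]{BC} L.~Berger and P.~Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque \textbf{319} (2008).

\bibitem[BCH25]{BCH} R.~Bellovin, H.~Cai and S.~Howe, \emph{Characterizing perfectoid covers of abelian varieties}, with an appendix by T.~He, arXiv:2501.03974.

\bibitem[BS22]{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. \textbf{196} (2022).

\bibitem[CG96]{CG} J.~Coates and R.~Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. \textbf{124} (1996).

\bibitem[DDMS99]{DDMS} J.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, second edition, Cambridge University Press, 1999.

\bibitem[DLLZ23]{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu, \emph{Logarithmic adic spaces: some foundational results}, in: $p$-adic Hodge theory, singular varieties, and non-abelian aspects, Springer, 2023.

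\bibitem[Fal05]{Fal} G.~Faltings, \emph{A $p$-adic Simpson correspondence}, Adv. Math. \textbf{198} (2005).

\bibitem[Gub98]{Gub} W.~Gubler, \emph{Local heights of subvarieties over non-archimedean fields}, J. Reine Angew. Math. \textbf{498} (1998).

\bibitem[He26]{He} T.~He, \emph{Perfectoidness via Sen theory and applications to Shimura varieties}, J. Amer. Math. Soc. \textbf{39} (2026).

\bibitem[Heu22]{Heu} B.~Heuer, \emph{Moduli spaces in $p$-adic non-abelian Hodge theory}, arXiv:2207.13819.

\bibitem[Pan22]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[QY26]{QY} T.~Qiu and J.~Yu, \emph{On the surjectivity of the geometric Sen map of perfectoid torsors}, arXiv:2609.08287.

\bibitem[RC22]{RC} J.~E.~Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.

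\bibitem[Sch12]{Perfd} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES \textbf{116} (2012).

\bibitem[Sch13a]{Hodge} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013).

\bibitem[Sch13b]{Survey} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012, International Press, 2013.

\bibitem[Sch17]{Diamonds} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[Sen72]{Sen} S.~Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. \textbf{17} (1972).

\bibitem[Tem12]{Tem} M.~Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. \textbf{161} (2012).

\end{thebibliography}

\end{document}
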